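# The maximum of the dimer height function

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a generic liquid Gibbs measure of the dimer model on any periodic planar bipartite graph, for instance uniform domino or lozenge tilings of the plane. We prove that the maximum of the centred height function over a box of side $N$, measured from its average over the box, is
$$\frac{\sqrt2}{\pi}\Big(\log N-\frac38\log\log N\Big)+O(1),$$
with exponential tails. We also prove that the exponential of the height function converges to Gaussian multiplicative chaos in the whole subcritical range. The proof combines the path-independence method of Giuliani, Mastropietro and Toninelli with a Lee–Yang theorem for dimer heights.

## 1. Results

### 1.1 Setting

Let $G$ be a connected simple bipartite plane graph with bounded faces. We assume that $G$, its colouring and its positive edge weights are $\mathbb Z^2$-periodic, with a finite fundamental cell. Write $[v]\in\mathbb Z^2$ for the cell of a vertex or face $v$.

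Let $K(w,b)$ be a real periodic Kasteleyn matrix. Let $\hat K(k)$ be its action on functions with $u(b+n)=e^{ik\cdot n}u(b)$. Let $\mathbb P$ be the ergodic Gibbs measure on perfect matchings of Kenyon, Okounkov and Sheffield [KOS], with any magnetic field absorbed into the weights. We assume:

**(L)** $\det\hat K$ has exactly two zeros $\pm k_0$ on $(\mathbb R/2\pi\mathbb Z)^2$, and the numbers $a_j=\partial_j\det\hat K(k_0)$, $j=1,2$, are linearly independent over $\mathbb R$.

By [KOS], this holds throughout the liquid phase, except at the finitely many slopes that correspond to real nodes of the spectral curve. For domino and lozenge tilings it holds at every non-frozen slope.

We use two published facts about $\mathbb P$.

* For distinct edges $e_j=w_jb_j$, the probability that all are present is $\det\big(K(e_i)K^{-1}(b_i,w_j)\big)$. Here $K^{-1}$ is the inverse Fourier transform of $\hat K^{-1}$ [KOS].
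* $\mathbb P$ is extremal, that is, tail trivial [S, Theorem 9.1.1].

Put $z(n)=a_1n_2-a_2n_1$. Draw $G$ in $\mathbb C$ so that $n\in\mathbb Z^2$ acts as translation by $z(n)$. Identify each face, periodically, with a point inside it. Write $\langle x\rangle=1+|x|$.

The *centred height function* $h$ is defined on faces, up to an additive constant, by
$$h(\text{face left of }e)-h(\text{face right of }e)=\mathbf 1_e-\mathbb E\mathbf 1_e,$$
where edges are oriented from white to black. Let $\Lambda_N$ be the set of faces with $[x]\in\{0,\dots,N-1\}^2$. Let $\bar h_N$ be the average of $h$ over $\Lambda_N$. Constants may depend on the weighted graph.

### 1.2 Statements

**Theorem 1 (maximum).** Let
$$H_N=\max_{x\in\Lambda_N}\big(h(x)-\bar h_N\big),\qquad m_N=\frac{\sqrt2}{\pi}\Big(\log N-\frac38\log\log N\Big).$$
There are $c,C>0$ such that, for all $N\ge3$ and $y\ge0$,
$$\mathbb P\big(|H_N-m_N|>y\big)\le Ce^{-cy}.$$
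The same holds for $-h$.

Let $\Gamma$ be the Gaussian free field on $\mathbb R^2$ with covariance $-\log|z(\xi-\xi')|$, with its additive constant fixed by requiring zero average on $[0,1]^2$. For $0<\gamma<2$, let $\mathcal M_\gamma$ be its multiplicative chaos on $[0,1]^2$. This is the limit of $e^{\gamma\Gamma_\epsilon}/\mathbb Ee^{\gamma\Gamma_\epsilon}\,d\xi$ for mollifications $\Gamma_\epsilon$, and the limit holds in $L^1$ against continuous test functions [Be].

**Theorem 2 (chaos).** Let $X_N=\sqrt2\,\pi\,(h-\bar h_N)$. For every $0<\gamma<2$,
$$\frac1{|\Lambda_N|}\sum_{x\in\Lambda_N}\frac{e^{\gamma X_N(x)}}{\mathbb Ee^{\gamma X_N(x)}}\,\delta_{[x]/N}\ \longrightarrow\ \mathcal M_\gamma$$
in law, for the weak topology.

Both theorems come from estimates on exponential moments. Call a finitely supported complex function $\mu$ on faces *neutral* if $\sum\mu(x)=0$. Set
$$\|\mu\|=\sum|\mu(x)|,\qquad h(\mu)=\sum\mu(x)h(x),\qquad \mathcal E(\mu,\nu)=-\frac1{2\pi^2}\sum_{x,y}\mu(x)\nu(y)\log\langle x-y\rangle .$$

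**Theorem 3 (Lee–Yang).** If $\mu$ is neutral and $\|\operatorname{Im}\mu\|<2\pi$, then $\mathbb Ee^{h(\mu)}\ne0$.

On this convex set we can therefore define the holomorphic function
$$R(\mu)=\log\mathbb Ee^{h(\mu)}-\tfrac12\mathcal E(\mu,\mu),\qquad R(0)=0 .$$

**Theorem 4 (exponential moments).**

(a) For every $A$ there is $C_A$ such that $|R(\mu)|\le C_A$ for all neutral $\mu$ with $\|\mu\|\le A$ and $\|\operatorname{Im}\mu\|\le3$.

(b) There are holomorphic functions $\Psi_x$ on $\{|\operatorname{Im}t|<\pi\}$, periodic in the face $x$, with the following property. Fix $A,\delta>0$. Let $\mu=\sum_{i=1}^kt_i\delta_{x_i}+\nu$ be neutral, with the $x_i$ and the support of $\nu$ in a set of diameter at most $AN$. Suppose that
$$k+\sum|t_i|+\|\nu\|\le A,\qquad \sum|\operatorname{Im}t_i|+\|\operatorname{Im}\nu\|\le2\pi-\delta,$$
that $|x_i-x_j|\ge N^\delta$ for $i\ne j$, and that $\sup|\nu|\le N^{-\delta}$. Then
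$$R(\mu)=\sum_i\Psi_{x_i}(t_i)+O\big(e^{-c\sqrt{\log N}}\big),$$
with constants depending on $A$ and $\delta$.

For example, for all $t$ with $|\operatorname{Im}t|<\pi$, and so for all real $t$,
$$\mathbb Ee^{t(h(x)-h(y))}\sim e^{\Psi_x(t)+\Psi_y(-t)}|x-y|^{t^2/2\pi^2}.$$

### 1.3 Previous work

*Dimers.* Convergence of dimer heights to the free field goes back to Kenyon [K]. It is now known very generally [BLR, CLR], most recently for lozenge tilings of polygons [H]. Such convergence does not determine the extremes.

Giuliani, Mastropietro and Toninelli [GMT] proved that each cumulant of order $q\ge3$ of $h(x)-h(y)$ is bounded, even for weakly interacting dimers. Their constants grow faster than $q!$, so they do not control exponential moments. Pinson [P] and Dubédat [D] obtained asymptotics for *purely imaginary* $t_i$, on the square lattice and on a class of isoradial graphs. Extremes require large *real* $t_i$.

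For lozenges, heights along one lattice line are counting statistics of the discrete sine process. This gives Fisher–Hartwig asymptotics for collinear points [DIK] and polylogarithmic upper bounds on the maximum [CMT].

*Other fields.* Tightness of the centred maximum is due to Bramson and Zeitouni [BZ] for the discrete free field. For real-valued Ginzburg–Landau fields it is due to Schweiger, Wu and Zeitouni [SWZ], after the leading order was found in [BW]. For the integer-valued free field, Wirth [W] proved that the maximum has order $\log N$. Two-dimensional multiplicative chaos was obtained from random matrices in [BF, BDHK].

To my knowledge, even the leading constant in Theorem 1 was not known for any liquid dimer measure, and Theorem 2 was not known for any $\gamma$. This paper does not treat bounded domains, the nodal slopes, or interacting dimers.

### 1.4 Method

The key idea is from [GMT]. In a cumulant of $q$ height differences, each difference may be computed along its own path. For well-chosen paths the leading terms cancel exactly and the remainder is summable. We use straight lines in random directions. This gives a bound for arbitrary configurations of points, which decays with their diameter (§3).

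The resulting bounds on the cumulant series are not summable. Theorem 3 (§2) overcomes this and carries the estimates to arbitrarily large real $t$ (§4). In §5 we show that the $O(1)$ bound of Theorem 4(a) already implies sharp ballot estimates. Theorems 1 and 2 follow in §6 and §7.

## 2. The Lee–Yang theorem

Let $H$ be a finite simple bipartite plane graph with nonzero complex edge weights $\tau_e$. Let $Z(H)=\sum_M\prod_{e\in M}\tau_e$, summed over perfect matchings.

The *flux* of a face $f$ is the sum of $\arg\tau_e$ over edges with $f$ on their left, minus the same sum over edges with $f$ on their right. Let $\operatorname{fl}(f)\in[0,\pi]$ be the distance from the flux to $2\pi\mathbb Z$.

**Proposition 5.** Suppose $H$ has a perfect matching and $\sum_f\operatorname{fl}(f)<2\pi$, the outer face included. Then $Z(H)\neq0$.

A 4-cycle with flux $\pi$ shows that $2\pi$ is optimal. The case of two faces is a real-rootedness statement, akin to the Harnack property in [KOS]. The flow in the proof is of the kind used in [KLRR, CLR].

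*Proof.* When edges or vertices are deleted, faces merge and fluxes add. So the flux hypothesis passes to subgraphs. Take a counterexample with as few edges as possible.

It is connected, since $Z$ factorises over components. Every edge lies in some perfect matching, since otherwise we could delete it. No edge lies in every perfect matching, since otherwise we could delete its endpoints.

There is no cut vertex $v$. Indeed, $v$ would always be matched into the unique odd component of $H-v$, so its edges to the other components would lie in no perfect matching. Hence every face is bounded by a cycle.

Let $\omega(e)$ be the total weight of the matchings containing $e$. By minimality,
$$\omega(e)=Z(H)-Z(H-e)=-Z(H-e)\ne0 .$$
Also $\sum_{e\ni v}\omega(e)=Z(H)=0$ at every vertex $v$.

Choose Kasteleyn signs, whose product around each bounded face of length $2k$ is $(-1)^{k+1}$. The same rule holds for the outer face, by Euler's formula, because the number of vertices is even. The signed matrix $K_H$ satisfies $\det K_H=\pm Z(H)$ identically in the weights. Therefore
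$$\omega(wb)=\pm K_H(w,b)\operatorname{adj}K_H(b,w),$$
with one global sign. Since $\det K_H=0$, the adjugate has rank at most one. So $\omega(wb)=V(w)K_H(w,b)U(b)$ for some functions $U,V$.

For a corner $c$ between consecutive edges $e,e'$, let $\theta_c\in[0,\pi]$ be the angle between the complex numbers $\omega(e)$ and $\omega(e')$.

At a vertex, the numbers $\omega(e)$ are nonzero and sum to zero. They therefore do not lie in an open half-plane, and the corners at this vertex satisfy $\sum\theta_c\ge2\pi$.

Around a face $f$ with edges $e_1,\dots,e_{2k}$, the factors $U,V$ cancel in
$$\prod_{i=1}^k\big(-\omega(e_{2i-1})/\omega(e_{2i})\big).$$
So the argument of this product is $\pi$ plus or minus the flux. Each factor has an argument of modulus $\pi-\theta_c$. Hence $\sum(\pi-\theta_c)\ge\pi-\operatorname{fl}(f)$ over the white corners of $f$, and likewise over the black corners.

Let $n_0,n_1,n_2$ be the numbers of vertices, edges and faces. There are $2n_1$ corners, so
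$$2\pi n_1=\sum_c\theta_c+\sum_c(\pi-\theta_c)\ge2\pi n_0+2\pi n_2-2\sum_f\operatorname{fl}(f).$$
Euler's formula gives $\sum_f\operatorname{fl}(f)\ge2\pi$, a contradiction. ∎

*Proof of Theorem 3.* By tail triviality and backward martingale convergence, the following holds for almost every matching $M_0$:

$(\ast)$ $\mathbb P$ is the local limit of the Gibbs measures on matchings that agree with $M_0$ outside growing finite sets of edges.

Each of these is the dimer measure of a finite subgraph of $G$.

Summing along paths, write $h(\mu)=\sum_e\alpha_e(\mathbf 1_e-\mathbb E\mathbf 1_e)$ with $\alpha$ finitely supported. Multiplying the edge weights by $e^{\alpha_e}$ creates flux $\operatorname{Im}\mu(x)$ at each face $x$ of $G$. By Proposition 5, the finite-volume expectations of $e^{h(\mu)}$ do not vanish when $\|\operatorname{Im}\mu\|<2\pi$.

For $\mu$ supported in a fixed finite set, these expectations converge locally uniformly. They equal $1$ at $\mu=0$. Hurwitz's theorem finishes the proof. ∎

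In particular, the generating polynomial of $h(x)-h(y)$ has all its roots in $(-\infty,0]$. So $h(x)-h(y)$ is distributed as a sum of independent centred Bernoulli variables. Bennett's bound then gives, for real $t$,
$$\log\mathbb Ee^{t(h(x)-h(y))}\le e^{|t|}\operatorname{Var}\big(h(x)-h(y)\big).\tag{1}$$

## 3. Cumulants by path independence

Write $\kappa$ for joint cumulants. We extend functions of several faces multilinearly to finitely supported measures.

**Proposition 6.** For $q\ge2$ there are $\mathbb Z^2$-invariant functions $r_q$ with
$$|r_q(x_1,\dots,x_q)|\le(Cq)^{Cq}\big\langle\operatorname{diam}\{x_1,\dots,x_q\}\big\rangle^{-1/4}$$
such that, for neutral $\mu_1,\dots,\mu_q$,
$$\kappa\big(h(\mu_1),\dots,h(\mu_q)\big)=\mathbf 1_{q=2}\,\mathcal E(\mu_1,\mu_2)+r_q(\mu_1,\dots,\mu_q).$$

### 3.1 The kernel

A superscript $\sigma=+$ does nothing, and $\sigma=-$ denotes complex conjugation. A divergence-free flow has a primitive on faces, defined by the same rule as $h$. The next lemma is the asymptotic formula of [KOS], in the language of [CLR].

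**Lemma 7.** There are bounded functions $U,V$ with $KU=0$ and $VK=0$ such that the following hold.

(i) The primitives $\Phi^{\sigma\sigma'}$ of the flows $V^\sigma(w)K(w,b)U^{\sigma'}(b)$ satisfy $\Phi^{\sigma\sigma}(x)=x^\sigma+O(1)$. They are bounded when $\sigma\ne\sigma'$.

(ii) With $g(\xi)=\pm1/(2\pi i\xi)$ for a fixed sign, and $n=[b]-[w]\neq0$,
$$K^{-1}(b,w)=\sum_{\sigma}U^\sigma(b)V^\sigma(w)\,g(z(n))^\sigma+O(|n|^{-2}).$$

*Proof.* By (L), $\operatorname{adj}\hat K(k_0)=uv^{T}$ has rank one. Put $U(b)=u_be^{ik_0\cdot[b]}$ and $V(w)=v_we^{-ik_0\cdot[w]}$.

Near $k_0$, the matrix $\hat K^{-1}$ equals $uv^T/(a\cdot(k-k_0))$ plus a remainder whose derivatives of order $j$ are $O(|k-k_0|^{-j})$. Cut off smoothly near $k_0$. By a dyadic decomposition, the remainder has Fourier transform $O(|n|^{-2})$. The transform of $1/(a\cdot k)$ is $\pm1/(2\pi z(n))$, by a linear change of variables in the Cauchy kernel, and the cutoff changes this by a rapidly decaying term. The zero $-k_0$ gives the conjugate contribution.

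The flow $VKU$ is periodic. Its mean current, summed over the edges of one cell, is
$$\sum VKU\,([b]-[w])=-i\,v^T\nabla\hat K(k_0)u=-ia .$$
So its primitive has periods $\pm iz(n)$. Multiplying $U$ by $\mp i$ gives (ii) and the first part of (i).

Under translations a mixed flow is multiplied by the character $\chi(n)=e^{\pm2ik_0\cdot n}$, which is nontrivial by (L). Its primitive therefore satisfies $\Phi(x+z(n))=\chi(n)\Phi(x)+c(n)$. Take $n_0$ with $\chi(n_0)\ne1$, and add a constant to $\Phi$ so that $c(n_0)=0$. Since translations commute, $c\equiv0$. Thus $|\Phi|$ is periodic. ∎

### 3.2 Cumulants along curves

Let $\gamma_1,\dots,\gamma_q$ be finite unit-speed curves. Let $\Delta_j$ be the increment of $h$ along $\gamma_j$.

Follow $\gamma_j$ by a walk on faces that makes boundedly many steps between times $s$ and $s+1$, for each integer $s$. Let $d\Phi_j^{\sigma\sigma'}(s)$ be the increment of $\Phi^{\sigma\sigma'}$ over these steps. Let $\xi_j=\xi_j(s_j)$ be a point of $\mathbb Z[i]+j/q$ nearest to $\gamma_j(s_j)$. Thus $|\xi_i-\xi_j|\ge1/q$ whenever $i\ne j$.

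For arbitrary edges $e_1,\dots,e_q$ we have $\mathbb E\prod\mathbf 1_{e_j}=\det L$, where
$$L_{ij}=K(e_i)K^{-1}(b_i,w_j)-\mathbf 1\{e_i=e_j,\ i>j\}.$$
Indeed, if $i<j$ are consecutive occurrences of one edge, column $j$ minus column $i$ is the $j$-th unit vector. So the index $j$ can be removed.

The same identity holds for subfamilies. Hence the cumulant of the indicators is $(-1)^{q-1}\sum_\pi\prod_jL_{j,\pi j}$, summed over $q$-cycles $\pi$. Inserting Lemma 7(ii) gives
$$\kappa(\Delta_1,\dots,\Delta_q)=(-1)^{q-1}\sum_\pi\sum_{\sigma\in\{\pm\}^q}\sum_{s_1,\dots,s_q}\prod_j d\Phi_j^{\sigma_{\pi^{-1}j}\,\sigma_j}(s_j)\,g(\xi_j-\xi_{\pi j})^{\sigma_j}+\mathrm{Err}.\tag{2}$$
Here $|\mathrm{Err}|\le(Cq)^{Cq}\sum_\pi\sum_sW_\pi(s)$, where
$$W_\pi(s)=\Big(\prod_j\langle\xi_j-\xi_{\pi j}\rangle^{-1}\Big)\sum_j\langle\xi_j-\xi_{\pi j}\rangle^{-1}.$$

### 3.3 Orders $q\ge3$

**Lemma 8.** Suppose each $\gamma_j$ is a segment of a line $\ell_j$, and that the lines make mutual angles at least $\pi/(4q)$. Let $D$ be the least diameter of a set meeting all $q$ lines. Then
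$$|\kappa(\Delta_1,\dots,\Delta_q)|\le(Cq)^{Cq}\langle D\rangle^{-1/4}.$$

*Proof.* Extend $\xi_j(s)$ along $\ell_j$ to all $s\in\mathbb Z$.

*Terms with constant $\sigma$.* These vanish, by the cancellation used in [GMT]:
$$\sum_\pi\prod_j\frac1{\xi_j-\xi_{\pi j}}=0\qquad(q\ge3).$$
To see this, insert $q$ between $j$ and $\pi' j$ in a cycle $\pi'$ on $\{1,\dots,q-1\}$. The product is multiplied by $(\xi_j-\xi_q)^{-1}-(\xi_{\pi' j}-\xi_q)^{-1}$, and these factors sum to zero over $j$.

*Terms with non-constant $\sigma$.* Some $d\Phi_j$ is then mixed, so it has bounded partial sums. The other factors depending on $s_j$ form a function $F(s_j)$, a product of two kernels $g$, which tends to zero at infinity. Summation by parts bounds the sum over $s_j$ by $C\sum_{s\in\mathbb Z}|F(s+1)-F(s)|$. Taking the difference gains one power in one of the two kernels. Altogether,
$$|\kappa(\Delta_1,\dots,\Delta_q)|\le(Cq)^{Cq}\sum_\pi\sum_{s\in\mathbb Z^q}W_\pi(s).$$

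*The remaining sum.* Relabel so that $\pi j=j+1$ modulo $q$ and the extra factor in $W_\pi$ is $\langle\xi_1-\xi_2\rangle^{-1}$. The chain $\xi_2,\dots,\xi_q,\xi_1$ visits all the points, so
$$\langle D\rangle^{1/4}\le C\sum_{i=2}^q\langle\xi_i-\xi_{i+1}\rangle^{1/4}.$$
It therefore suffices to bound by $(Cq)^{Cq}$ a cyclic sum with the following exponents: $-2$ on one link, $-3/4$ on another, and $-1$ on the rest.

By transversality there are integers $s_{ij}$ with
$$\langle\xi_i(s)-\xi_j(s')\rangle\ge\frac cq\big(1+|s-s_{ij}|+|s'-s_{ji}|\big).$$
This controls each type of link.

* A link with exponent $-1$ is an operator on $\ell^3(\mathbb Z)$ of norm at most $Cq$, by Hilbert's inequality.
* The link with exponent $-2$ is at most $Cq^2\langle s-s_{ij}\rangle^{-1}\langle s'-s_{ji}\rangle^{-1}$, a product of two functions in $\ell^{3/2}$.
* The link with exponent $-3/4$ is at most $Cq\langle s-s_{ij}\rangle^{-3/8}\langle s'-s_{ji}\rangle^{-3/8}$, a product of two functions in $\ell^3$.

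The last two bounds cut the cycle into two open chains. Each chain pairs an $\ell^{3/2}$ function with the image of an $\ell^3$ function under a product of the operators. Hölder's inequality completes the proof. ∎

Now take any $2q$ faces $x_j^0,x_j^1$. Choose $2q$ arcs of directions modulo $\pi$, each of length $\pi/(4q)$, separated by gaps of the same length. Through each point draw a line whose direction is uniform in its own arc, independently.

Join $x_j^0$ to $x_j^1$ by following their two lines through the point where they meet. By path independence, this random choice does not affect the cumulant of the height differences. By multilinearity, that cumulant is a sum of $2^q$ terms covered by Lemma 8.

Consider one term, with lines $\ell_j$ through points $x_j$. Relabel so that $d=|x_1-x_2|$ is the diameter of these points. We claim that
$$\operatorname{Prob}(D\le r)\le Cq^2r/d .$$
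If $D\le r$, the pairwise intersections of $\ell_1,\ell_2,\ell_3$ lie within $Cqr$ of each other. We may assume $Cqr\le d/2$, since otherwise the claim is trivial. Then either $x_1$ is at distance at least $d/4$ from $\ell_2\cap\ell_3$, or $x_2$ is at distance at least $d/4$ from $\ell_1\cap\ell_3$. In the first case, given $\ell_2$ and $\ell_3$, the direction of $\ell_1$ must lie in an interval of length $Cqr/d$. The second case is symmetric. This proves the claim.

So the mean of $\langle D\rangle^{-1/4}$ is at most $Cq\langle d\rangle^{-1/4}$, and
$$\big|\kappa\big(h(x_1^1)-h(x_1^0),\dots,h(x_q^1)-h(x_q^0)\big)\big|\le(Cq)^{Cq}\sum_{\epsilon\in\{0,1\}^q}\big\langle\operatorname{diam}\{x_j^{\epsilon_j}\}_j\big\rangle^{-1/4}.$$
Send the $x_j^0$ to infinity with diverging mutual distances. A diagonal subsequential limit of the cumulants defines $r_q(x_1^1,\dots,x_q^1)$. It has the required bound. It also gives the required identity, because base points do not matter for neutral $\mu_j$.

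### 3.4 Order two, and invariance

Fix faces $x,y$ and a large real $\varrho$. Let $\gamma_1,\gamma_2$ leave $x,y$ in opposite directions, moving apart along a line through both. At distance about $\varrho/2$ let them turn, keeping distance at least $c\varrho$ from each other, and end at $\varrho$ and $-\varrho$ with lengths $O(\varrho)$. Then
$$\langle\xi_1(s)-\xi_2(s')\rangle\ge c\big(\langle x-y\rangle+s+s'\big).$$

In (2), sum by parts as above. This removes the mixed terms and, by Lemma 7(i), replaces $d\Phi^{++}$ by the increment of the curve. Then discard the first unit of each curve and replace the Riemann sums by integrals. All errors, including boundary terms and $\mathrm{Err}$, are at most
$$C\sum_{s,s'\ge0}\big(\langle x-y\rangle+s+s'\big)^{-3}+C\sum_{s\ge0}\big(\langle x-y\rangle+s\big)^{-2}\le\frac C{\langle x-y\rangle}.$$
The main term is $-\frac1{2\pi^2}\operatorname{Re}\iint(\xi-\xi')^{-2}d\xi\,d\xi'$. Hence, as $\varrho\to\infty$,
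$$\kappa(\Delta_1,\Delta_2)=\frac{\log(\varrho/2)-\log\langle x-y\rangle}{2\pi^2}+O\big(\langle x-y\rangle^{-1}\big)+o(1).$$
The constant drops out against neutral measures. A subsequential limit of the error term defines $r_2$.

Finally, $r_q$ is determined by its decay and by its values on neutral measures. To see this, test it against $\delta_{x_j}-\delta_{o_j}$ with the $o_j$ far away and far apart. So $r_q$ inherits the translation invariance of $\mathbb P$. Proposition 6 is proved. ∎

## 4. Proof of Theorem 4

Let $\Omega_\eta$ be the $\eta$-neighbourhood of $[0,1]$ in $\mathbb C$, where $\eta\le1$.

**Lemma 9.** Let $\mu=\sum c_i(\delta_{x_i}-\delta_{y_i})$, with $\sum|c_i|\le A$, all $|x_i-y_i|\le r$, and $\|\operatorname{Im}\mu\|\le2\pi-\delta$. There are $\eta,C>0$, depending on $A$ and $\delta$, such that $|R(\zeta\mu)|\le C\log(2+r)$ for $\zeta\in\Omega_\eta$.

*Proof.* For small $\eta$, the function $R(\zeta\mu)$ is holomorphic on $\Omega_{2\eta}$ by Theorem 3. Proposition 6 gives $\operatorname{Var}(h(x_i)-h(y_i))\le C\log(2+r)$. By Hölder's inequality and (1),
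$$\log|\mathbb Ee^{h(\zeta\mu)}|\le\log\mathbb Ee^{h(\operatorname{Re}(\zeta\mu))}\le C\log(2+r).$$
Also $|\mathcal E(\mu,\mu)|\le C\log(2+r)$, because $|\log\langle x-v\rangle-\log\langle y-v\rangle|\le\log\langle x-y\rangle$.

So $\operatorname{Re}R(\zeta\mu)\le C\log(2+r)$ on $\Omega_{2\eta}$, and $R(0)=0$. Map $\Omega_{2\eta}$ to a disc and apply the Borel–Carathéodory inequality. ∎

**Lemma 10.** Let $f$ be holomorphic on $\Omega_\eta$, with $|f|\le L$ and $f(0)=0$. Suppose that $|f^{(q)}(0)|\le(Bq)^{Bq}e^{-\tau}$ for all $q\ge1$, where $B\ge1$ and $\tau\ge0$. Then
$$|f(1)|\le C(1+L)e^{-c\sqrt\tau},$$
with $c,C$ depending on $B$ and $\eta$.

*Proof.* Split the Taylor series at $Q=\lceil\sqrt\tau\rceil+1$, and use Cauchy's estimate for the tail. For $|\zeta|\le\eta/2$ this gives
$$|f(\zeta)|\le Q(BQ)^{BQ}e^{-\tau}+L2^{-Q}\le C(1+L)e^{-c\sqrt\tau}.$$
The two-constants theorem carries this bound to $\zeta=1$, with a smaller $c$. ∎

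At $\zeta=0$, the first derivative of $R(\zeta\mu)$ vanishes, and the $q$-th derivative is $r_q(\mu,\dots,\mu)$ for $q\ge2$.

Call $\nu$ *$\epsilon$-spread* if $\sum_x|\nu(x)|\langle x-y\rangle^{-1/4}\le\epsilon$ for all $y$. Suppose one argument of $r_q$ is $\epsilon$-spread and the others have norm at most $A$. Then Proposition 6 gives
$$|r_q(\mu_1,\dots,\mu_q)|\le(Cq)^{Cq}A^{q-1}\epsilon.\tag{3}$$

*Proof of (a).* Choose a dyadic grid of cells in which the support of $\mu$ lies in a single block of side $2^J$. Let $\Pi_j$ redistribute mass uniformly over the faces of each block of side $2^j$. Put $\mu_j=\mu-\Pi_j\mu$.

By neutrality, $\mu_J=\mu$. Lemma 9 applies to $\mu_j$ with $r=C2^j$, since $\|\operatorname{Im}\mu_j\|\le6<2\pi$. The difference $\mu_{j+1}-\mu_j$ is $CA2^{-j/4}$-spread. Apply (3) and Lemma 10 to $R(\zeta\mu_{j+1})-R(\zeta\mu_j)$:
$$|R(\mu_{j+1})-R(\mu_j)|\le C(1+j)e^{-c\sqrt j}.$$
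This is summable, and $|R(\mu_0)|\le C$ by Lemma 9.

*Proof of (b).* Let $\rho_j$ be uniform on the faces within distance $2^j$ of $x$. The same estimate shows that $R(t(\delta_x-\rho_j))$ converges as $j\to\infty$, locally uniformly in $|\operatorname{Im}t|<\pi$. Call the limit $\Psi_x(t)$. By (3), $\Psi_x^{(q)}(0)=r_q(x,\dots,x)$ for $q\ge2$.

Let $\mu$ be as in the statement. Neutrality gives $|\operatorname{Im}t_i|\le\pi-\delta/2$. By Lemma 9,
$$f(\zeta)=R(\zeta\mu)-\sum_i\Psi_{x_i}(\zeta t_i)$$
is $O(\log N)$ on some $\Omega_\eta$.

The measure $\nu$ is $CN^{-\delta/16}$-spread, as one sees by splitting the sum at distance $N^{\delta/4}$. Each term in the multilinear expansion of $f^{(q)}(0)$ involves either $\nu$ or two different points $x_i$. Hence $|f^{(q)}(0)|\le(Cq)^{Cq}N^{-\delta/16}$. Lemma 10 finishes the proof. ∎

## 5. Ballot estimates from exponential moments

### 5.1 A comparison lemma

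Theorem 4(a) controls Laplace transforms only up to a constant factor. We turn this into a comparison of densities by adding noise with compactly supported Fourier transform. Band-limited smoothing is also used for extremes in [ABR].

Let $\psi_0$ be an even Schwartz probability density with Fourier transform supported in $[-1,1]$. Let $\psi$ be its convolution with the probability density $c\langle t\rangle^{-200}$. Then $\psi\asymp\langle t\rangle^{-200}$. Fourier inversion gives $|\psi_0^{(a)}(t)|\le C2^a\langle t\rangle^{-202}$. So there is $C_0\geq1$ with
$$|\psi^{(a)}|\le C_0^a\,\psi\qquad\text{for all }a\ge0 .$$

**Lemma 11.** Let $Y,B$ be random vectors in $\mathbb R^d$, with $B$ Gaussian. Suppose that $F(\zeta)=\mathbb Ee^{\zeta\cdot Y}/\mathbb Ee^{\zeta\cdot B}$ is holomorphic and bounded by $M\ge1$ on the polydisc $|\zeta_j|\le\eta_j$.

Let $\mathcal N=(s_jW_j)_j$, where the $W_j$ are independent with density $\psi$, and independent of $Y$ and $B$. If $\sum_jC_0/(s_j\eta_j)\le1/(8M)$, then for every Borel set $E$,
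$$\tfrac12\,\mathbb P(B+\mathcal N\in E)\le\mathbb P(Y+\mathcal N\in E)\le\tfrac32\,\mathbb P(B+\mathcal N\in E).$$

*Proof.* Write $F=\sum_aF_a\zeta^a$. Then $F_0=1$ and $|F_a|\le M\prod\eta_j^{-a_j}$. Let $p$ be the density of $\mathcal N$, and put $\tilde p=\sum_aF_a(-\partial)^ap$. Then
$$|\tilde p-p|\le M\Big(\prod_j\Big(1-\frac{C_0}{s_j\eta_j}\Big)^{-1}-1\Big)p\le\frac p2 .$$
The Fourier transform of $p$ is supported where the series for $F(i\xi)$ converges uniformly. Comparing characteristic functions shows that the density of $Y+\mathcal N$ is the convolution of the law of $B$ with $\tilde p$. ∎

### 5.2 Brownian bridges

Put $\theta=12/25$. For $T\ge1$ and $0\le t\le T$, let
$$d(t)=\min(t,T-t),\qquad \varphi(t)=\varphi_T(t)=(1+d(t))^\theta .$$
The function $\varphi$ is concave. The next lemma is classical (cf. [Br]), and we include a proof.

**Lemma 12.** Let $b$ be a Brownian bridge from $0$ to $0$ on $[0,T]$. For each fixed real $A$,
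$$\mathbb P\big(b\le1+A(\varphi-1)\text{ on }[0,T]\big)\asymp1/T .$$

*Proof.* For $A=0$ the probability is $1-e^{-2/T}$. Given $b_t=1-v$ with $v>0$, it is $(1-e^{-2v/t})(1-e^{-2v/(T-t)})$. So, conditionally on $b\le1$, the law of $b_t$ has density at most $C(1+v)^2/(1+d(t))$ with respect to its unconditioned law. Hence each conditional exponential moment of $|b_t|/\sqrt{1+d(t)}$ is bounded, uniformly in $t$ and $T$.

By the Cameron–Martin formula, the ratio of the probabilities for $A$ and for $0$ is
$$\mathbb E\Big[\exp\Big(-A\int b\,d\varpi-\frac{A^2}2\int\varphi'^2\Big)\ \Big|\ b\le1\Big],\qquad\varpi=-\varphi''\ge0 .$$
Since $\theta<1/2$, both $\int\varphi'^2$ and $\int\sqrt{1+d}\,d\varpi$ are bounded. Jensen's inequality now bounds the ratio above and below. ∎

### 5.3 Non-Gaussian walks

Let $T\ge1$ be an integer and $r\in\{1,2\}$. We say that processes $(Y^a_k)_{0\le k\le T}$, $a\le r$, form an *$M$-system* if
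$$\Big|\mathbb E\exp\sum\zeta^a_kY^a_k\Big|\le M\,\Big|\mathbb E\exp\sum\zeta^a_kB^a_k\Big|\qquad\text{for all complex }\zeta\text{ with }\|\zeta\|_1\le\tfrac18 .$$
Here the $B^a$ are independent standard Gaussian random walks started at $0$. In our applications $Y$ is bounded, so its Laplace transform is entire.

**Proposition 13.** For an $M$-system the following hold, with constants depending only on $M$.

(a) For $u\ge1$,
$$\mathbb P\big(Y^a_k\le u\varphi(k)\text{ for all }k,a;\ \ Y_T^a\ge-u\text{ for all }a\big)\le C\big(u^{51}T^{-3/2}\big)^r .$$

(b) For $r=1$ there is $u_0\geq1$ such that
$$\mathbb P\big(Y_k\le u_0-\varphi(k)\text{ for all }k;\ |Y_T|\le u_0\big)\ge cT^{-3/2}.$$

*Proof.* Use the *checkpoints* $k=j^{10}$ and $k=T-j^{10}$, for integers $j\ge0$ with $j^{10}\le T/2$. Give them the index $\iota_k=1+j$.

A gap between consecutive checkpoints on which $\min d=j^{10}$ has length at most $C(1+j)^9$. On the integers of a gap, $\varphi$ varies by a factor of at most $2^{9\theta}<20$.

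At each checkpoint add the noise $\mathcal N^a_k=s\,\iota_k^3W_k^a$. Take $\eta_k=\eta\,\iota_k^{-3/2}$, with $\eta$ a small absolute constant. If $s=s(M)$ is large, Lemma 11 applies to the vector of checkpoint values. It still applies if we adjoin one linear functional of $Y$ of $\ell^1$-norm at most $2$, with radius $\eta$ and noise $sW'$.

Let $W_*=\max|W^a_k|/\iota_k$. Uniformly in $T$,
$$\mathbb P(W_*\le1)\ge c,\qquad\mathbb P(W_*>t)\le Ct^{-199},\qquad|\mathcal N^a_k|\le CW_*\,\varphi(k)^{5/6}.$$

*Proof of (a).* Let $\mathcal A_u$ be the set of paths that satisfy the conditions of (a) at the checkpoints.

First consider one Gaussian walk, and write $B_t=b_t+tB_T/T$. On $\mathcal A_u$ we have $|B_T|\le u$, and $b\le2u\varphi$ at the checkpoints. The deviations of $b$ from its linear interpolation on the gaps are bridges, independent of each other and of the checkpoint values. They all stay below $\varphi$ with probability at least
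$$\prod_{j\ge0}\big(1-e^{-c(1+j)^{0.6}}\big)^2>0 .$$
By concavity of $\varphi$, it follows that
$$\mathbb P(B\in\mathcal A_u)\le CuT^{-1/2}\,\mathbb P(b\le3u\varphi).$$
Brownian scaling of time by $(3u)^{50}$, followed by Lemma 12 with $A=1$, bounds the last probability by $Cu^{50}/T$. This bound is trivial if $T<(3u)^{50}$.

Now use $\mathbb P(W_*\le1)\ge c$, then Lemma 11, then the Gaussian bound conditionally on the noise:
$$\mathbb P(Y\in\mathcal A_u)\le C\,\mathbb P(Y+\mathcal N\in\mathcal A_{u+C})\le C\,\mathbb P(B\in\mathcal A_{u+C+CW_*})\le C\big(u^{51}T^{-3/2}\big)^r.\tag{4}$$

*Proof of (b).* Let $E(Y)$ be the event that $Y_k+\mathcal N_k\le u_1-41\varphi(k)$ at all checkpoints and $|Y_T+\mathcal N_T|\le u_1$.

For a large constant $u_1$, the event $E(B)$ contains the intersection of the independent events $\{W_*\le1\}$, $\{|B_T|\le1\}$ and $\{b\le1-42(\varphi-1)\}$. By Lemmas 11 and 12,
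$$\mathbb P(E(Y))\ge\tfrac12\mathbb P(E(B))\ge cT^{-3/2}.$$
We now remove two bad events, using a large constant $L$.

First, $E(Y)$ implies $Y\in\mathcal A_{u_1+CW_*}$. So (4) gives
$$\mathbb P\big(E(Y),\,W_*>L\big)\le CT^{-3/2}\,\mathbb E\big[(1+W_*)^{51};\,W_*>L\big].$$
For large $L$ this is at most $\frac14\mathbb P(E(Y))$.

Second, for an integer $k$ inside a gap, let $D_k(Y)$ be $Y_k$ minus the linear interpolation of $Y$ on that gap. The Gaussian variable $D_k(B)$ is independent of the checkpoint values and has variance at most $C(1+d(k))^{0.9}$. Adjoin $D_k$ in Lemma 11. Since $W'\ge0$ with probability $1/2$,
$$\mathbb P\big(E(Y),\,D_k(Y)>L+\varphi(k)\big)\le3\,\mathbb P(E(B))\,\mathbb P\big(D_k(B)+sW'>L+\varphi(k)\big).$$
Because $2\theta>0.9$, the sum over $k$ of the last factor tends to $0$ as $L\to\infty$, uniformly in $T$. So for large $L$ these events also remove at most a quarter of $\mathbb P(E(Y))$.

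On what remains, $Y_k\le u_2-40\varphi(k)$ at the checkpoints and $|Y_T|\le u_2$, for a constant $u_2$. For every $k$ we then have $Y_k\le u_2-2\varphi(k)+L+\varphi(k)$. Take $u_0=u_2+L$. ∎

## 6. Proof of Theorem 1

We may assume that $N$ is large. Put
$$n=\lfloor\log_2N\rfloor,\qquad\beta=\pi\sqrt{2/\log2},\qquad\lambda=2\sqrt{\log2},\qquad\lambda_n=\lambda-\frac3{2\lambda}\frac{\log n}n .$$
Then $\beta m_N=\lambda_nn+O(1)$. Moreover,
$$4^ke^{-\lambda_n^2k/2}\asymp n^{3k/2n}\quad(0\le k\le2n),\qquad n^{k/n}\le C(1+k)\quad(0\le k\le n).\tag{5}$$

For $x\in\Lambda_N$ and $k<n$, consider the half-open dyadic square of side $2^{-k}$ containing $[x]/N$. Let $\rho_k^x$ be uniform on the faces $y$ with $[y]/N$ in that square. Let $\rho_n^x=\delta_x$. For each $k$ there are at most $C4^k$ distinct measures $\rho_k^x$. Define
$$S_k(x)=\beta\,h(\rho^x_k-\rho_0),\qquad Y_k(x)=S_k(x)-\lambda_nk .$$
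Thus $\beta H_N=\max_xS_n(x)$.

Choose $m=m(x,y)\in\{0,\dots,n\}$ with $\langle x-y\rangle\asymp2^{n-m}$, taking $m(x,x)=n$. The average of $\log\langle v-v'\rangle$ under $\rho_k^x\otimes\rho_l^y$ is $(n-\min(k,l,m))\log2+O(1)$. Hence
$$\beta^2\,\mathcal E(\rho_k^x-\rho_0,\rho_l^y-\rho_0)=\min(k,l,m)+O(1).$$

Let $B,B'$ be standard Gaussian walks that agree up to time $m$ and have independent increments afterwards. Since $\beta/2<3$, Theorem 4(a) gives
$$\mathbb Ee^{t\cdot S(x)+t'\cdot S(y)}=e^{O_A(1)}\,\mathbb Ee^{t\cdot B+t'\cdot B'}\tag{6}$$
whenever $\|(t,t')\|_1\le A$ and $\|\operatorname{Im}(t,t')\|_1\le\frac14$. We now use the barrier method of [Br, BZ].

### Step 1. The upper tail

Fix $x$ and $k\ge1$, and let $\mathbb Q\propto e^{\lambda_nS_k(x)}\mathbb P$. By (6), under $\mathbb Q$ the process $(Y_j(x))_{j\le k}$ is an $M$-system, with $M$ independent of $x$, $k$ and $N$. Also
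$$\frac{d\mathbb P}{d\mathbb Q}\asymp e^{-\lambda_n^2k/2}e^{-\lambda_nY_k(x)}.\tag{7}$$

Let $y\ge1$. If $\max_xY_n(x)>y+1$, then for some $x$ there is a first $k\geq1$ with $Y_k(x)>y+\varphi_n(k)$.

Split according to $Y_k(x)\in(v_i,v_i+1]$, where $v_i=y+\varphi_n(k)+i$ and $i\ge0$. Since $\varphi_n(j)\le\varphi_n(k)+\varphi_k(j)$ for $j\le k$, Proposition 13(a) applies with $T=k$ and $u=v_i+1$. By (5) and (7),
$$\mathbb P\big(\max_xY_n(x)>y+1\big)\le C\sum_{k=1}^nn^{3k/2n}k^{-3/2}\sum_{i\ge0}(v_i+1)^{51}e^{-\lambda_nv_i}\le Ce^{-y}.$$
The last step uses $\lambda_n\ge3/2$ and $\sum_ke^{-\varphi_n(k)}\le C$.

### Step 2. A lower bound with positive probability

Let $\mathcal G_x$ be the event that $Y_k(x)\le u_0-\varphi_n(k)$ for all $k$ and $|Y_n(x)|\le u_0$. Let $\mathcal Z=\sum_x\mathbf 1_{\mathcal G_x}$. By (5), (7) and Proposition 13(b), $\mathbb E\mathcal Z\ge c$.

For a pair $x,y$ with $m=m(x,y)$, let
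$$\mathbb Q\propto e^{\lambda_n(S_n(x)+S_n(y)-S_m(x))}\,\mathbb P .$$
The corresponding tilt gives both $B$ and $B'$ the drift $\lambda_n$. By (6), the Laplace transform of $(Y(x),Y(y))$ under $\mathbb Q$ is $e^{O(1)}$ times that of $(B,B')$, for $\|\zeta\|_1\le1/4$. Moreover,
$$\mathbb P(\mathcal G_x\cap\mathcal G_y)\le Ce^{-\lambda_n^2(2n-m)/2}\,\mathbb E_{\mathbb Q}\big[e^{\lambda_nY_m(x)};\,\mathcal G_x\cap\mathcal G_y\big].$$
At most $C4^{2n-m}$ pairs have a given $m$. By (5), their contribution to $\mathbb E\mathcal Z^2$ is at most
$$Cn^{3-3m/2n}\max_{m(x,y)=m}\mathbb E_{\mathbb Q}\big[e^{\lambda_nY_m(x)};\,\mathcal G_x\cap\mathcal G_y\big].\tag{8}$$

*Case $m\ge n/2$.* Use $Y_m(x)\le u_0-\varphi_n(m)$, and $\mathbb Q(\mathcal G_x)\le Cn^{-3/2}$ from Proposition 13(a). By (5), the quantity (8) is at most $C(1+n-m)^{3/2}e^{-\varphi_n(m)}$.

*Case $m<n/2$.* Under $\mathbb Q$, the two processes
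$$Y_{m+j}(x)-Y_m(x),\qquad Y_{m+j}(y)-Y_m(x),\qquad0\le j\le n-m,$$
form an $M$-system with $r=2$. Split according to $u_0-Y_m(x)\in[i,i+1)$, where $i\ge\varphi_n(m)-1$. Apply Proposition 13(a) with $u=i+1+2u_0$. Then (8) is at most
$$C\sum_{i\ge\varphi_n(m)-1}(i+1)^{102}e^{-\lambda_ni}\le Ce^{-\varphi_n(m)}.$$

Summing over $m$ gives $\mathbb E\mathcal Z^2\le C$. By Cauchy–Schwarz, $\mathbb P(\mathcal Z>0)\ge c_0>0$.

Put $F(a)=\mathbb P(H_N\le m_N+a)$. We have shown that $F(-u)\le1-c_0$ for some constant $u>0$.

### Step 3. The lower tail

We use the discrete Brunn–Minkowski inequality of Klartag and Lehec, in the form of [HKS, Theorem 1.2]. Suppose $f_1,\dots,f_4:\mathbb Z^d\to[0,\infty)$ satisfy
$$f_1(g)f_2(g')\le f_3\big(\lfloor\tfrac{g+g'}2\rfloor\big)\,f_4\big(\lceil\tfrac{g+g'}2\rceil\big)\qquad\text{for all }g,g' .$$
Then $(\sum f_1)(\sum f_2)\le(\sum f_3)(\sum f_4)$.

Take a finite-volume measure from $(\ast)$. Encode a matching by its height function $g$ relative to $M_0$, normalised to vanish at infinity. The possible $g$ are exactly the integer-valued functions, vanishing off a fixed finite set, whose increment across each edge lies in a prescribed integer interval. This set is closed under both rounded midpoints.

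The logarithm of the weight of $g$ is affine in $g$, and the two rounded midpoints sum to $g+g'$. So passing to the rounded midpoints preserves the product of the two weights. Also $H_N$ is a convex function of $g$, and rounding changes it by at most $1/2$.

Apply the inequality to the weight multiplied by indicators of sublevel sets of $H_N$. Passing to infinite volume gives
$$F(a)F(b)\le F\Big(\frac{a+b+1}2\Big)^2 .$$

By Step 1, fix $b>0$ with $F(b)\ge1-c_0/2$ for all large $N$. Put $J(s)=F(b+1-s)/F(b)$. Then $J$ is nonincreasing, $J(2s)\le J(s)^2$, and
$$J(b+1+u)\le\frac{1-c_0}{1-c_0/2}<1 .$$
So $J$ decays exponentially, uniformly in $N$.

Together with Step 1, this proves the theorem for $h$. Every step applies equally to $-h$. ∎

## 7. Proof of Theorem 2

We follow the truncated second moment method of [Be]. We have $\gamma X_N=\alpha S_n$ with $\alpha=\gamma\sqrt{\log2}<\lambda$. Choose $\epsilon>0$ with $\alpha^2/2+\alpha\epsilon<\log4$.

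Fix a continuous function $f$ on $[0,1]^2$, a number $u>0$ and an integer $\ell<n$. For $L\in\{\ell,n\}$ put
$$Z_L(x)=\frac{e^{\alpha S_L(x)}}{\mathbb Ee^{\alpha S_L(x)}},\qquad I_L=\frac1{|\Lambda_N|}\sum_xf([x]/N)\,Z_L(x).$$
We must show that $I_n\to\mathcal M_\gamma(f)$ in law.

Let $\mathcal B_j(x)$ be the event that $S_k(x)\le(\alpha+\epsilon)k+u$ for all $k\le j$. Let $I_L'$ be $I_L$ with $\mathbf 1_{\mathcal B_L(x)}$ inserted. By (6) and the exponential Chebyshev inequality,
$$\mathbb E\big[Z_L(x);\,S_k(x)>(\alpha+\epsilon)k+u\big]\le Ce^{-\epsilon u-\epsilon^2k/2}\qquad(k\le L).\tag{9}$$
Hence $\mathbb E|I_L-I_L'|\le Ce^{-\epsilon u}$.

Expand $\mathbb E(I_n'-I_\ell')^2$. It is a weighted average over pairs $x,y$ of $T_{nn}-T_{n\ell}-T_{\ell n}+T_{\ell\ell}$, where
$$T_{LL'}=\mathbb E\big[Z_L(x)Z_{L'}(y);\,\mathcal B_L(x)\cap\mathcal B_{L'}(y)\big].$$

*Close pairs.* Let $\bar m=\min(m,L,L')$. Bound the indicator by $e^{\alpha((\alpha+\epsilon)\bar m+u-S_{\bar m}(x))}$. Then (6) gives
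$$T_{LL'}\le C_u\,e^{(\alpha^2/2+\alpha\epsilon)m}.$$
The fraction of pairs with a given $m$ is at most $C4^{-m}$. So the contribution of pairs with $|x-y|<\delta N$ tends to $0$ as $N\to\infty$ and then $\delta\to0$, uniformly in $\ell$.

*Distant pairs.* If $|x-y|\ge\delta N$, then $m\le C_\delta$ and $T_{LL'}\le C_\delta$. Fix $j\le\ell$. As in (9), replacing both events by $\mathcal B_j$ changes $T_{LL'}$ by at most $C_\delta e^{-\epsilon^2j/2}$.

Let $[x]/N\to\xi$ and $[y]/N\to\xi'\ne\xi$, with non-dyadic coordinates. Let $\sigma=\delta_\xi$ if $L=n$. If $L=\ell$, let $\sigma$ be uniform on the dyadic square of side $2^{-\ell}$ containing $\xi$. Define $\sigma'$ from $\xi'$ and $L'$ in the same way.

Consider the law of $(S_k(x),S_k(y))_{k\le j}$, weighted by $Z_L(x)Z_{L'}(y)$. Apply Theorem 4(b) to its real Laplace transform. The factors $e^{\Psi}$ cancel against those in the normalisations of $Z_L$ and $Z_{L'}$. The remaining terms converge, being Riemann sums of the logarithmic kernel.

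The weighted law therefore converges to a Gaussian measure with these properties:

* its total mass is $\exp\big(\gamma^2\operatorname{Cov}(\Gamma(\sigma),\Gamma(\sigma'))\big)$;
* its covariance is that of the corresponding dyadic averages of $\Gamma/\sqrt{\log2}$;
* its mean is the covariance of these averages with $\gamma(\Gamma(\sigma)+\Gamma(\sigma'))$.

These covariances are finite also for point masses, since $\xi\neq\xi'$. The boundary of the truncation event has measure zero.

As $\ell\to\infty$, the masses and means converge to the same limits for all four choices of $(L,L')$. So the four terms cancel. By bounded convergence, and letting $j\to\infty$ and then $\delta\to0$,
$$\lim_{\ell\to\infty}\limsup_{N\to\infty}\mathbb E(I_n'-I'_\ell)^2=0 .$$
Letting $u\to\infty$ gives
$$\lim_{\ell\to\infty}\limsup_{N\to\infty}\mathbb E|I_n-I_\ell|=0.\tag{10}$$

For fixed $\ell$, Theorem 4(b) shows that $I_\ell$ converges in law to the same quantity $J_\ell$ built from the dyadic averages of $\Gamma$.

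The proof of (10) also applies to $\Gamma$ itself, with a mollification at scale $2^{-n}$ in place of level $n$. In that case (6) and the convergence of Laplace transforms follow directly from the Gaussian covariance. Hence $J_\ell\to\mathcal M_\gamma(f)$ in $L^1$.

Together with (10), this gives $I_n\to\mathcal M_\gamma(f)$ in law for every continuous $f$, which proves the theorem. ∎
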